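\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}

\title[Local indicability and groups of deficiency one]{Local indicability of $\ell^2$-aspherical complexes and Bieri's conjecture on groups of deficiency one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of an aspherical $2$-complex with vanishing second $\ell^2$-Betti number is locally indicable. This was previously known under the assumption of the Atiyah conjecture, which now follows for these groups. We use this result to prove a conjecture of R.~Bieri: if a group of deficiency one is an ascending HNN extension of a finitely generated group, then the base is free. It follows that a group of positive deficiency without non-abelian free subgroups is infinite cyclic or a solvable Baumslag--Solitar group. We also show that, among groups of geometric dimension at most two, amenable groups are solvable and groups of homological dimension one are locally free.
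\end{abstract}

\maketitle

\section{Introduction}

The deficiency of a finite presentation is the number of generators minus the number of relators. Groups with a presentation of deficiency at least two are large \cite{BP}, but much less is known in deficiency one. This class contains the knot groups, the two-generator one-relator groups and the ascending HNN extensions of free groups of finite rank. Bieri studied the groups of deficiency one which are ascending HNN extensions of a finitely generated group $B$ \cite{Bi3}. They have aspherical presentations, and his conjecture predicts that $B$ is free. When $B$ is normal this is a theorem of Kochloukova \cite{Ko}. A related problem is whether a group of deficiency one without non-abelian free subgroups must be infinite cyclic or a Baumslag--Solitar group $BS(1,n)=\langle a,t \mid tat^{-1}=a^n\rangle$. Wilson proved this for solvable groups \cite{Wil}. Recently, Fisher and Linton confirmed Bieri's conjecture for groups which satisfy the Atiyah conjecture \cite{FL}.

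The Atiyah conjecture appears in several other results on $2$-dimensional groups. Recall that a group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$. Wise conjectured that the vanishing of the second $\ell^2$-Betti number of an aspherical $2$-complex is tied to non-positive immersions and to coherence \cite{Wi1}, and he showed that non-positive immersions imply local indicability \cite{Wi2}. Jaikin-Zapirain and Linton proved that a group $G$ of cohomological dimension two with $b_2^{(2)}(G)=0$ is locally indicable and homologically coherent, provided that it satisfies the Atiyah conjecture \cite{JL}. Under the same assumption, Kropholler, Linnell and L\"uck proved that groups of homological dimension one are locally free \cite{KLL}. Since locally indicable groups satisfy the Atiyah conjecture \cite{JLA}, what is missing in all these results is an independent proof of local indicability.

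Our method resembles the I-test of Barmak and Minian \cite{BM}, which rules out $2$-cycles in the universal cover of a complex by assigning weights to the cells, by means of a homomorphism to $\R$, and showing that a term of extremal weight cannot cancel. In \cite[Theorem 5.4]{BM} this argument is repeated along a chain of subgroups which are assumed to be indicable. Arguments with extremal terms in cyclic covers go back to Adams \cite{Ad}, and their iteration in towers is due to Howie \cite{Ho}.

In this paper we apply the arguments of Adams and Howie to chains with coefficients in $\ell^2G$, and obtain indicability as the conclusion. The absence of $2$-cycles with these coefficients is inherited by infinite cyclic covers and by subcomplexes, and therefore by every stage of a tower. At the top of the tower we compute the Euler characteristic in two ways. This proves that the fundamental group of an aspherical $2$-complex with vanishing second $\ell^2$-Betti number is locally indicable (Theorem \ref{main}). Such a group is then left-orderable and homologically coherent, and it satisfies the Atiyah conjecture.

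We use this result to prove Bieri's conjecture (Theorem \ref{bieri}) and to classify the groups of positive deficiency without non-abelian free subgroups (Theorem \ref{tits}). We also show that in a group of positive deficiency, every infinite finitely generated normal subgroup of infinite index is free.

The last section deals with two questions on groups of small dimension: whether amenable groups of cohomological dimension two are solvable, and whether groups of homological dimension one are locally free. We answer both affirmatively for groups which have a $2$-dimensional classifying space. We do not settle them without this hypothesis.

\section{$\ell^2$-aspherical complexes}\label{secmain}

Let $G$ be a group. We regard the Hilbert space $\ell^2G$ as a right $\Z G$-module. Left multiplication makes it a Hilbert $G$-module of von Neumann dimension one. Let $Y$ be a connected CW-complex and let $\rho:\pi_1(Y)\to G$ be a homomorphism. Then $\ell^2G$ is a local system on $Y$. The cellular chain complex $C_*(Y;\ell^2G)$ is an algebraic direct sum of copies of $\ell^2G$, one for each cell. No completion is taken when $Y$ is infinite.

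If $Y$ is finite, the boundary maps are bounded $G$-equivariant operators, and we denote by $b_i(Y;G)$ the von Neumann dimension of the $i$-th reduced homology. We write $b_i^{(2)}(G)$ for the $\ell^2$-Betti numbers of $G$, and $b_i(Y)$, $b_i(G)$ for the ordinary rational Betti numbers. We need the following standard facts about a finite connected complex $Y$ of dimension at most two (see \cite[Theorems 1.12, 1.35 and 6.54]{Lu}).

\begin{enumerate}
\item[(a)] $\chi(Y)=b_0(Y;G)-b_1(Y;G)+b_2(Y;G)$.
\item[(b)] If $\rho$ is onto, then $b_0(Y;G)=1/|G|$, which is read as $0$ when $G$ is infinite, and $b_1(Y;G)\ge b_1^{(2)}(G)$. Equality holds if $\rho$ is an isomorphism.
\item[(c)] $b_2(Y;G)=0$ if and only if $H_2(Y;\ell^2G)=0$.
\end{enumerate}

\begin{defi}
A connected CW-complex $X$ of dimension at most two, with fundamental group $G$, is \emph{$\ell^2$-aspherical} if $H_2(X;\ell^2G)=0$. We do not assume that $X$ is finite.
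\end{defi}

\begin{remark}\label{equiv}
Since $\Z G\subseteq \ell^2G$, the universal cover $\widetilde X$ of an $\ell^2$-aspherical complex has no $2$-cycles. Thus $X$ is aspherical. For any aspherical $2$-complex $X$, the second homology with coefficients in $\ell^2G$, or in the von Neumann algebra of $G$, is the directed union of the second homologies of its finite subcomplexes. By (c) and the cofinality of the dimension function \cite[Theorem 6.7]{Lu}, $X$ is $\ell^2$-aspherical if and only if $b_2^{(2)}(G)=0$.
\end{remark}

\begin{remark}\label{covers}
If $X$ is $\ell^2$-aspherical, so is the cover $Z$ associated to any subgroup $H\le G$. Indeed, $\ell^2H\otimes_{\Z H}\Z G$ is the submodule of $\ell^2G$ which consists of the elements supported on finitely many cosets $Hg$. Since $C_*(\widetilde X)$ is free over $\Z G$, the complex $C_*(Z;\ell^2H)=\ell^2H\otimes_{\Z H}C_*(\widetilde X)$ embeds in $C_*(X;\ell^2G)$.
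\end{remark}

The following lemma is Adams' argument \cite{Ad}, with arbitrary local coefficients. If $t$ generates the group of deck transformations, the I-test looks at the lowest power of $t$ in a cycle. Here we look at the lowest power of $t-1$.

\begin{lemma}\label{cyclic}
Let $Y$ be a connected complex of dimension at most two and let $M$ be a local system on $Y$ such that $H_2(Y;M)=0$. If $p:Y'\to Y$ is an infinite cyclic cover, then $H_2(Y_1;p^*M)=0$ for every subcomplex $Y_1$ of $Y'$.
\end{lemma}
\begin{proof}
There are no $3$-cells, so it suffices to prove that $C'=C_*(Y';p^*M)$ has no nonzero $2$-cycles. Let $C=C_*(Y;M)$. A generator $t$ of the deck group acts on $C'$ as a chain automorphism, because $pt=p$. By choosing one lift of each cell of $Y$, we identify $C'_k$ with the group $C_k[t,t^{-1}]$ of Laurent polynomials with coefficients in $C_k$. The chain map $p_*:C'\to C$ is then the evaluation at $t=1$.

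Suppose $z\in C'_2$ is a nonzero cycle. A Laurent polynomial which vanishes at $1$ is divisible by $t-1$, and the division decreases the difference between the highest and the lowest exponent. Therefore $z=(t-1)^ky$ for some $k\ge 0$ and some $y\in C'_2$ with $y(1)\neq 0$. We have $(t-1)^k\partial y=0$, and $t-1$ is injective on $C'_1$. Hence $\partial y=0$. Then $y(1)=p_*(y)$ is a nonzero $2$-cycle in $C$, a contradiction.
\end{proof}

We now iterate this lemma, following Howie's tower construction \cite{Ho}.

\begin{lemma}\label{tower}
Let $Z$ be a simplicial complex of dimension at most two and let $M$ be a local system on $Z$ such that $H_2(Z;M)=0$. Let $P$ be a finite connected simplicial complex and $f:P\to Z$ a simplicial map. Then $f$ factors as
$$P\xrightarrow{\ h\ }Y\xrightarrow{\ g\ }Z,$$
where $Y$ is a finite connected complex of dimension at most two, $H_2(Y;g^*M)=0$ and $b_1(Y)\le b_1(P)$.
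\end{lemma}
\begin{proof}
Consider all the factorizations $f=gh$ into simplicial maps such that $h:P\to Y$ is onto, $\dim Y\le 2$ and $H_2(Y;g^*M)=0$. There is at least one, with $Y=f(P)$. In each of them $Y$ is finite and connected, and it has at most as many vertices as $P$. Choose one in which $Y$ has the maximum number of vertices.

Suppose $b_1(Y)>b_1(P)$. Then $h^*:H^1(Y;\Z)\to H^1(P;\Z)$ is not injective, so there is an epimorphism $\pi_1(Y)\to\Z$ which is trivial on $h_*(\pi_1(P))$. Let $p:Y'\to Y$ be the associated connected infinite cyclic cover, with the induced triangulation. The map $h$ lifts to a simplicial map $h':P\to Y'$. Let $Y_1=h'(P)$. By Lemma \ref{cyclic}, the factorization $P\to Y_1\to Z$ is one of those considered above.

The map $p|_{Y_1}:Y_1\to Y$ is onto, so by maximality it is bijective on vertices. A surjective simplicial map which is bijective on vertices is an isomorphism. Its inverse is a section of $p$. This is absurd, since $Y'$ is connected and $p$ has more than one sheet.
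\end{proof}

\begin{theorem}\label{main}
Let $G$ be the fundamental group of an $\ell^2$-aspherical complex. Then every nontrivial finitely generated subgroup $H$ of $G$ satisfies
$$b_1(H)\ge 1+b_1^{(2)}(H).$$
In particular, $G$ is locally indicable.
\end{theorem}
\begin{proof}
By Remark \ref{covers}, $H$ is the fundamental group of an $\ell^2$-aspherical complex $Z$. Every CW-complex is homotopy equivalent to a simplicial complex of the same dimension \cite[Theorem 2C.5]{Ha}, so we may assume that $Z$ is simplicial.

Let $F\to H$ be an epimorphism from a free group of finite rank. The kernel of $F^{ab}\to H^{ab}$ is generated by the classes of finitely many elements $r_1,\ldots,r_m$ of the kernel of $F\to H$. Let $P$ be the complex of the presentation whose generators are a basis of $F$ and whose relators are $r_1,\ldots,r_m$. Then $b_1(P)=b_1(H)$, and there is a map $f:P\to Z$ which induces an epimorphism $\pi_1(P)\to H$. By simplicial approximation, we may assume that $P$ is a finite simplicial complex and that $f$ is simplicial.

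Apply Lemma \ref{tower} with $M=\ell^2H$, and let $g:Y\to Z$ be the map obtained. The ordinary Betti numbers of $Y$ give
\begin{equation}\label{lower}
\chi(Y)=1-b_1(Y)+b_2(Y)\ge 1-b_1(H).
\end{equation}
On the other hand, $g_*:\pi_1(Y)\to H$ is onto because $f$ factors through $g$, and $H_2(Y;\ell^2H)=0$. By (a), (b) and (c),
\begin{equation}\label{upper}
\chi(Y)=\frac{1}{|H|}-b_1(Y;H)\le \frac1{|H|}-b_1^{(2)}(H).
\end{equation}
From (\ref{lower}) and (\ref{upper}) we obtain $b_1(H)\ge 1-1/|H|+b_1^{(2)}(H)$. This number is positive because $H\neq 1$. Therefore $H$ maps onto $\Z$. In particular $H$ is infinite, and the inequality of the statement follows.
\end{proof}

Recall that a group is \emph{homologically coherent} if all its finitely generated subgroups are of type $\FP_2$ over $\Z$. The following result is \cite[Theorem 1.2]{JL}.

\begin{theorem}[Jaikin-Zapirain--Linton]\label{jl}
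A locally indicable group of cohomological dimension two with trivial second $\ell^2$-Betti number is homologically coherent.
\end{theorem}

\begin{coro}\label{conseq}
Let $G$ be the fundamental group of an $\ell^2$-aspherical complex. Then
\begin{enumerate}
\item $G$ is left-orderable and $KG$ has no zero divisors, for every field $K$,
\item $G$ satisfies the strong Atiyah conjecture over $\mathbb{C}$, and
\item every finitely generated subgroup of $G$ is of type $\FP$.
\end{enumerate}
\end{coro}
\begin{proof}
The first two statements hold for all locally indicable groups \cite{BH,Hig,JLA}. A finitely generated subgroup $H$ has $\cd H\le 2$ and $b_2^{(2)}(H)=0$, by Remarks \ref{equiv} and \ref{covers}. If $\cd H\le 1$, it is free \cite{St}. Otherwise it is of type $\FP_2$ by Theorems \ref{main} and \ref{jl}, and a group of type $\FP_2$ and cohomological dimension two is of type $\FP$.
\end{proof}

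\begin{example}
The hypothesis on $b_2^{(2)}$ cannot be omitted from Theorem \ref{main}. Higman's group $H$ is infinite and perfect, and it has an aspherical presentation with four generators and four relators. Hence $H*\Z$ has an aspherical presentation of deficiency one and is not locally indicable. The converse of the theorem fails for the product of two free groups of rank two, which is locally indicable and has $b_2^{(2)}=1$.
\end{example}

\section{Relationship with the I-test}

A square-summable chain need not have a term of least weight, so the proof of the I-test does not apply to it directly. In this section we see that a count of dimensions overcomes this difficulty. The counting argument is of a well-known type (cf. \cite{Li,Lu2}).

Let $\varphi:G\to\Z$ be an epimorphism. We call $\varphi(g)$ the \emph{weight} of $g$. A matrix $A$ of size $m\times m$ over $\Z G$ acts on $(\ell^2G)^m$ by right multiplication.

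\begin{lemma}\label{weights}
Suppose $A=A_0+A_1+\ldots+A_d$, where the entries of $A_j$ are supported on elements of weight $j$. If $A_0$ is injective on $(\ell^2G)^m$, so is $A$.
\end{lemma}
\begin{proof}
Let $N=\ker\varphi$ and let $t\in G$ be an element of weight $1$. For $L\ge1$, let $V_L\subseteq(\ell^2G)^m$ be the subspace of vectors supported on elements of weights $0,1,\ldots,L-1$. It is a Hilbert $N$-module of dimension $mL$. It is freely generated by the vectors $t^je_i$ with $0\le j<L$, where $e_1,\ldots,e_m$ is the standard basis.

If $\xi\in V_L$ is nonzero and $\xi_j$ is its component of least weight, then the component of weight $j$ of $\xi A$ is $\xi_jA_0\neq0$. Thus $A$ is injective on $V_L$, and the closure $W$ of $V_LA$ is an $N$-submodule of $V_{L+d}$ of dimension $mL$.

Let $\pi$ be the orthogonal projection onto the orthogonal complement of the image of $A$. It commutes with the left action of $G$, and the $G$-dimension of its image is $\kappa=\sum_i\langle\pi e_i,e_i\rangle$. The compression of $\pi$ to $V_{L+d}$ has $N$-trace
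$$\sum_{j=0}^{L+d-1}\sum_{i=1}^m\langle\pi t^je_i,t^je_i\rangle=(L+d)\kappa.$$
This compression is a positive contraction which vanishes on $W$, so its trace is at most $m(L+d)-mL=md$. Since $L$ is arbitrary, $\kappa=0$. Then the image of $A$ is dense. By additivity of the dimension, the kernel of $A$ has dimension zero, and hence it is trivial.
\end{proof}

Let $\langle x_1,\ldots,x_n\mid r_1,\ldots,r_m\rangle$ be a presentation of $G$. The second boundary map of its complex, with coefficients in $\ell^2G$, is right multiplication by the Fox matrix $(\partial r_j/\partial x_i)$, whose rows are indexed by the relators. Each occurrence of $x_i^{\pm1}$ in $r_j$ contributes a term $\pm g$, with $g\in G$, to the corresponding entry.

In these terms, the I-test \cite[Definition 2.5]{BM} requires a homomorphism $G\to\R$ and orderings of the relators and of $m$ of the generators with the following property. For each $k\le m$, the terms of least weight in the $k$-th column lie in the first $k$ rows, and exactly one of them lies in the $k$-th row.

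\begin{prop}
The complex of a presentation which satisfies the I-test is $\ell^2$-aspherical. In particular, the group presented is locally indicable.
\end{prop}
\begin{proof}
Once the orderings and the distinguished terms are fixed, the conditions on the weights of the generators are linear equations and inequalities with integer coefficients. They have a real solution, and therefore a rational one. So we may assume that the homomorphism is trivial or has image $\Z$.

Multiply each of the $m$ chosen columns on the right by an element of $G$ so that its least weight becomes $0$. We obtain a square matrix $A$ whose part $A_0$ of weight zero is triangular, with diagonal entries in $\pm G$. Then $A_0$ is invertible over $\Z G$. If the homomorphism is trivial, $A=A_0$. Otherwise $A$ is injective by Lemma \ref{weights}. In both cases the boundary map is injective.
\end{proof}

The same argument recovers a special case of L\"uck's theorem on mapping tori \cite{Lu2}, which we will need below. Recall that the \emph{ascending HNN extension} of a group $B$ with respect to an injective endomorphism $\theta$ is
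$$G=\langle B,t\mid tbt^{-1}=\theta(b),\ b\in B\rangle.$$
The subgroup $B$ is called the \emph{base}.

\begin{prop}[L\"uck]\label{torus}
If $G$ is an ascending HNN extension of a finitely generated group, then $b_1^{(2)}(G)=0$.
\end{prop}
\begin{proof}
Let $x_1,\ldots,x_n$ generate the base $B$ and let $w_j$ be a word in these generators which represents $\theta(x_j)$. Let $Y$ be the complex of the presentation
$$\langle x_1,\ldots,x_n,t\mid tx_jt^{-1}w_j^{-1},\ 1\le j\le n\rangle .$$
Then $\pi_1(Y)$ maps onto $G$. Over $\Z G$, the columns of the Fox matrix which correspond to $x_1,\ldots,x_n$ form the matrix $tI-J$, where $J$ has entries in $\Z B$. Give weight $0$ to the elements of $B$ and weight $-1$ to $t$. By Lemma \ref{weights}, $I-t^{-1}J$ is injective on $(\ell^2G)^n$, and then so is $tI-J$. Hence $b_2(Y;G)=0$. Since $\chi(Y)=0$ and $G$ is infinite, (a) and (b) give $b_1^{(2)}(G)\le b_1(Y;G)=0$.
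\end{proof}

\section{Bieri's conjecture}

We say that a group has \emph{positive deficiency} if it has a finite presentation with more generators than relators. The following conjecture comes from \cite{Bi3}. We state it in terms of HNN extensions.

\begin{conj}[Bieri]\label{conjbieri}
If a group of positive deficiency is an ascending HNN extension of a finitely generated group $B$, then $B$ is free.
\end{conj}

The connection with Section \ref{secmain} is given by the following observation (see \cite{Hil}).

\begin{lemma}\label{deficiency}
Let $X$ be the complex of a finite presentation of $G$ with more generators than relators. If $b_1^{(2)}(G)=0$, then $X$ is $\ell^2$-aspherical.
\end{lemma}
\begin{proof}
The group $G$ maps onto $\Z$, so it is infinite. By (a) and (b), $b_2(X;G)=\chi(X)\le0$. The result follows from (c).
\end{proof}

In particular, every group of positive deficiency with $b_1^{(2)}=0$ is locally indicable and has the properties listed in Corollary \ref{conseq}.

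The next lemma is probably well known (cf. \cite{BG}). We include a proof, which is again an argument with extremal terms.

\begin{lemma}\label{dimension}
Let $G$ be an ascending HNN extension of a group $B$ of type $\FP$. Then $\cd G>\cd B$.
\end{lemma}
\begin{proof}
Let $n=\cd B$ and suppose that $\cd G\le n$. Let $E=H^n(B;\Z G)$. Since $B$ has a resolution of length $n$ by finitely generated projective modules, $E$ is a finitely generated right $\Z G$-module. The Mayer--Vietoris sequence of the HNN extension \cite[Theorem 2.12]{Bi1} contains
$$E\xrightarrow{\ 1-\tau\ }E\longrightarrow H^{n+1}(G;\Z G)=0.$$
Here $\tau$ is the homomorphism of right $\Z G$-modules given on cochains by
$$(\tau c)(b_1,\ldots,b_n)=t^{-1}c(tb_1t^{-1},\ldots,tb_nt^{-1}).$$

Give weight $0$ to the elements of $B$ and weight $1$ to $t$. This decomposes $\Z G$ as a direct sum of left $\Z B$-modules. Since $B$ is of type $\FP$, we obtain a decomposition $E=\bigoplus_{j\in\Z}E_j$, and $\tau(E_j)\subseteq E_{j-1}$.

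Let $0\neq e\in E_j$ and write $e=(1-\tau)e'$. The component of greatest weight of $e'$ cannot cancel, so it is equal to $e$. Comparing the remaining components, we see that the component of weight $j-k$ of $e'$ is $\tau^ke$, for every $k\ge0$. Therefore $\tau^ke=0$ for $k$ large. Since $E$ is finitely generated, there exists $k$ such that $\tau^k=0$.

Let $B'=t^kBt^{-k}\le B$. The map $\tau^k$ is the restriction from $B$ to $B'$ followed by an isomorphism. Thus the restriction
$$H^n(B;M)\longrightarrow H^n(B';M)$$
is zero for $M=\Z G$. Then it is zero for the direct summand $M=\Z B$. It is zero for all free modules, because $H^n(B;-)$ commutes with direct sums, and for all $\Z B$-modules, because $H^n(B;-)$ is right exact.

Now let $W$ be any $\Z B'$-module and let $M$ be the coinduced $\Z B$-module. The isomorphism $H^n(B;M)\to H^n(B';W)$ of Shapiro's lemma factors through the restriction. Hence $H^n(B';W)=0$ for every $W$. This is a contradiction, since $B'\cong B$ has cohomological dimension $n$.
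\end{proof}

\begin{prop}\label{base}
Let $G$ be the fundamental group of an $\ell^2$-aspherical complex. If $G$ is an ascending HNN extension of a finitely generated group $B$, then $B$ is free.
\end{prop}
\begin{proof}
By Corollary \ref{conseq}, $B$ is of type $\FP$. By Lemma \ref{dimension}, $\cd B<\cd G\le 2$. Then $B$ is free by Stallings' theorem \cite{St}.
\end{proof}

\begin{theorem}\label{bieri}
Conjecture \ref{conjbieri} is true.
\end{theorem}
\begin{proof}
Let $G$ be as in the conjecture. By Proposition \ref{torus}, $b_1^{(2)}(G)=0$. By Lemma \ref{deficiency}, $G$ is the fundamental group of an $\ell^2$-aspherical complex, and Proposition \ref{base} applies.
\end{proof}

Bieri and Strebel proved that a group of type $\FP_2$ which maps onto $\Z$ is an HNN extension with finitely generated base and associated subgroups \cite[Theorem A]{BS}. If both associated subgroups are proper subgroups of the base, the extension contains a non-abelian free group. This gives the following result.

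\begin{theorem}[Bieri--Strebel]\label{bs}
A group of type $\FP_2$ which maps onto $\Z$ and has no non-abelian free subgroups is an ascending HNN extension of a finitely generated group.
\end{theorem}

\begin{theorem}\label{tits}
A group of positive deficiency either contains a non-abelian free subgroup, or it is isomorphic to $\Z$ or to $BS(1,n)$ for some $n\neq0$.
\end{theorem}
\begin{proof}
Such a group is finitely presented and maps onto $\Z$. If it has no non-abelian free subgroups, it is an ascending HNN extension of a finitely generated group $B$, by Theorem \ref{bs}. By Theorem \ref{bieri}, $B$ is free, so it is trivial or infinite cyclic.
\end{proof}

Kochloukova's theorem \cite{Ko} concerns finitely generated normal subgroups with infinite cyclic quotient. Our methods apply to any infinite quotient.

\begin{theorem}
Let $G$ be a group of positive deficiency and let $N$ be an infinite finitely generated normal subgroup of infinite index. Then $N$ is free.
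\end{theorem}
\begin{proof}
A group with an infinite finitely generated normal subgroup of infinite index has trivial first $\ell^2$-Betti number \cite[Th\'eor\`eme 6.8]{Ga}. By Lemma \ref{deficiency} and Corollary \ref{conseq}, $\cd G\le2$ and $N$ is of type $\FP$. In a finitely generated group of cohomological dimension at most two, a normal subgroup of type $\FP_2$ is free or has finite index \cite[Theorem B]{Bi2}.
\end{proof}

\section{Applications to groups of geometric dimension two}

Recall that a group has \emph{geometric dimension} at most two if it is the fundamental group of an aspherical complex of dimension at most two, not necessarily finite. We first extend Theorem \ref{tits} to subgroups.

\begin{prop}\label{subgroups}
Let $G$ be a group of geometric dimension at most two such that $b_2^{(2)}(G)=0$. Then every finitely generated subgroup of $G$ is cyclic, or is isomorphic to some $BS(1,n)$, or contains a non-abelian free subgroup.
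\end{prop}
\begin{proof}
Let $H\neq1$ be a finitely generated subgroup without non-abelian free subgroups. By Remarks \ref{equiv} and \ref{covers}, $H$ is the fundamental group of an $\ell^2$-aspherical complex. It maps onto $\Z$ by Theorem \ref{main} and it is of type $\FP$ by Corollary \ref{conseq}. By Theorem \ref{bs} and Proposition \ref{base}, $H$ is an ascending HNN extension of a free group, which must be trivial or infinite cyclic.
\end{proof}

Degrijse proved that an amenable group of cohomological dimension two is solvable if its integral group ring has no zero divisors \cite{De}. For groups of geometric dimension two, no hypothesis on the group ring is needed.

\begin{theorem}\label{amenable}
An amenable group of geometric dimension at most two is isomorphic to a subgroup of $\Q$ or to $BS(1,n)$ for some $n\neq0$.
\end{theorem}
\begin{proof}
An amenable group $G$ has $b_2^{(2)}(G)=0$ \cite{CG} and has no non-abelian free subgroups. By Proposition \ref{subgroups}, every finitely generated subgroup of $G$ is metabelian, and then so is $G$. By Gildenhuys' theorem \cite{Gi}, the solvable groups of cohomological dimension at most two are the groups in the statement.
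\end{proof}

In the same way, we can remove the Atiyah conjecture from the hypotheses of the theorem of Kropholler, Linnell and L\"uck \cite{KLL}.

\begin{theorem}\label{hd}
A group of homological dimension at most one and geometric dimension at most two is locally free.
\end{theorem}
\begin{proof}
Let $G$ be such a group and let $X$ be a classifying space of dimension at most two. Then $H_2(X;\ell^2G)=H_2(G;\ell^2G)=0$, so $X$ is $\ell^2$-aspherical. Let $H$ be a finitely generated subgroup of $G$. Its augmentation ideal is flat, since $H$ has homological dimension at most one, and it is finitely presented by Corollary \ref{conseq}. Therefore it is projective. Then $\cd H\le1$ and $H$ is free \cite{St}.
\end{proof}

\begin{remark}
We do not know whether Theorem \ref{main} holds for all groups of cohomological dimension two with $b_2^{(2)}=0$. The proof uses a map from the finite complex $P$ to a $2$-dimensional classifying space, and a projective resolution of length two does not provide such a map.

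A countable group of homological dimension one has cohomological dimension at most two \cite[Theorem 4.6]{Bi1}. Hence Theorem \ref{hd} shows that a finitely generated group of homological dimension one which is not free would have cohomological dimension two and geometric dimension three. By Theorem \ref{amenable}, the same holds for a non-solvable amenable group of cohomological dimension two.
\end{remark}

\end{document}
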